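\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\bc}{\mathbf{C}}
\newcommand{\bn}{\mathbf{N}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\br}{\mathbf{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\xx}{\mathscr{X}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
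\newcommand{\kB}{\mathfrak{B}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kw}{\mathfrak{w}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ec}{\mathrm{Ec}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gr}{\mathrm{Gr}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ep}{\epsilon}

\title[Finite generation and rationality]{Finite generation in the root valuations and the rationality conjecture for affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct commuting operators on the homology of affine Springer fibers, each of which widens one gap between the root valuations. For a given complex semisimple group, we prove that the integral homology groups of all the affine Springer fibers form finitely many finitely generated modules under these operators. The same holds for the fundamental domains of the split fibers. No purity is assumed. In type $A$ this proves the rationality conjecture of Z.~Chen over $\bc$. It also follows that the torsion is bounded in terms of the group, and that for split and elliptic elements purity is eventually periodic in the root valuations.
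\end{abstract}

\maketitle

\section{Introduction}

Put $F=\bc(\!(\ep)\!)$ and $\co=\bc[\![\ep]\!]$, and write $\val$ for the $\ep$-adic valuation of $\overline F$. We fix a simply connected semisimple group $G$ over $\bc$, a maximal torus $T$, and a partial affine flag variety $\xx=G(F)/\mathbf P$. An integral regular semisimple element $\gamma\in\kg(F)$ has the affine Springer fiber
$$
\xx_\gamma=\{g\in\xx\mid \Ad(g^{-1})\gamma\in\mathrm{Lie}(\mathbf P)\}.
$$
The fibers for a reductive group are disjoint unions of these. The lattice $\Lambda$ of $F$-rational cocharacters of the centralizer of $\gamma$ acts freely on $\xx_\gamma$, with compact quotient \cite{kl}.

Over $\overline F$ we can move $\gamma$ into $\kt$, and the Galois group then acts on it through an element $w$ of the Weyl group. Let $r_1<\dots<r_m$ be the positive values taken by $\val\,\alpha(\gamma)$ on the roots, and put $r_0=0$. Let $L_i$ be the Levi subgroup whose roots are those with $\val\,\alpha(\gamma)>r_i$, so that $L_0\supsetneq\dots\supsetneq L_m=T$. The triple $(w,L_\bullet,r)$ is the \emph{root valuation datum} of $\gamma$ \cite{gkm4}. Write $\gamma=\gamma_0+\dots+\gamma_m$, where $\gamma_i$ is central in $\kl_i$ and, for $i\ge1$, orthogonal to the center of $\kl_{i-1}$. For $n\in\bn^m$ put
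$$
\gamma(n)=\gamma_0+\sum_{i=1}^m\ep^{n_1+\dots+n_i}\gamma_i .
$$
This adds $n_i$ to the \emph{gap} $r_i-r_{i-1}$. Only finitely many data have all their gaps at most $1$, so finitely many families $\gamma(n)$ realize all the root valuation data of $G$.

The homology groups in such a family are linked by operators, obtained as follows. Multiply $\gamma_i,\dots,\gamma_m$ by $(\ep+z)^k$. For small $z\neq0$, the root valuations at $\ep=0$ do not change, and a split equivalued affine Springer fiber of $L_{i-1}$ appears at $\ep=-z$. When $z$ tends to $0$, each homology class $\theta$ of this second fiber yields a map from the homology for $\gamma(n)$ to that for $\gamma(n+k\be_i)$. We call it a \emph{fusion operator} of level $i$. These operators commute and have even homological degree.

\begin{thm}\label{main1}
For any integral regular semisimple $\gamma$, there are finitely many fusion operators $\theta_1,\dots,\theta_s$, each with $k\geq1$, such that
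$$
\bigoplus_{n\in\bn^m}H_*(\Lambda\backslash\xx_{\gamma(n)},\bz)
\quad\text{and}\quad
\bigoplus_{n\in\bn^m}H_*(\xx_{\gamma(n)},\bz)
$$
are finitely generated over $\bz[\theta_1,\dots,\theta_s]$ and $\bz[\Lambda][\theta_1,\dots,\theta_s]$ respectively.
\end{thm}

Now let $\xx$ be the affine grassmannian and let $\gamma\in\kt(\co)$. In order to replace $\xx_\gamma$ by a variety of finite type, Chen \cite{c1} used the polytope $\ec(x)$ spanned by the Iwasawa projections $f_B(x)\in X_*(T)$ of a point $x$, where $B$ runs through the Borel subgroups containing $T$. In \cite{c2} he defined the \emph{fundamental domain}, which up to translation is the projective variety
$$
F_\gamma=\{x\in\xx_\gamma\mid\ec(x)\subset\Pi_\gamma\},\qquad
\Pi_\gamma=\sum_{\alpha>0}\val\,\alpha(\gamma)\cdot[0,\alpha^\vee].
$$

\begin{thm}\label{main2}
For regular $\gamma\in\kt(\co)$, the group $H_*(F_\gamma,\bz)$ depends only on the root valuations, and $\bigoplus_n H_*(F_{\gamma(n)},\bz)$ is finitely generated over a polynomial ring in finitely many fusion operators, each with $k\geq 1$.
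\end{thm}

\begin{cor}\label{rational}
Let $P_n(q)$ be the Poincar\'e polynomial, over any field of coefficients, of $\Lambda\backslash\xx_{\gamma(n)}$, or of $F_{\gamma(n)}$ if $\gamma$ is split. Then $\sum_nP_n(q)\,t_1^{n_1}\cdots t_m^{n_m}$ is a rational function whose denominator is a product of factors $1-q^{2j}t_i^k$.

In particular, for $\mathrm{GL}_{d+1}$ let $P_{a_1,\dots,a_d}(q)$ be the Poincar\'e polynomial of $F_\gamma$, where $\gamma$ is diagonal and $\val\,\alpha_{ij}(\gamma)=\min(a_i,\dots,a_{j-1})$ for $i<j$. Then
$$
\sum_{a_1,\dots,a_d\ge1}P_{a_1,\dots,a_d}(q)\,t_1^{a_1}\cdots t_d^{a_d}\in\bq(q,t_1,\dots,t_d).
$$
\end{cor}

The last assertion is the rationality conjecture of \cite[\S1]{c2} for the ground field $\bc$. It was proved there for $\mathrm{GL}_2$ and $\mathrm{GL}_3$.

\begin{cor}\label{uniform}
There is an integer $N\geq1$, depending only on $G$, with the following properties.
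\begin{enumerate}
\item It kills the torsion of all the groups $H_*(\xx_\gamma,\bz)$, $H_*(\Lambda\backslash\xx_\gamma,\bz)$ and $H_*(F_\gamma,\bz)$.
\item Suppose that $\gamma$ is elliptic (resp.\ split) and that $r_i-r_{i-1}\ge N$. Then $\xx_\gamma$ (resp.\ $F_\gamma$) has pure cohomology if and only if $\xx_{\gamma(N\be_i)}$ (resp.\ $F_{\gamma(N\be_i)}$) has.
\end{enumerate}
\end{cor}

So, for a given group, finitely many elliptic and split elements determine which of them all are pure.

The proof of theorem \ref{main1} has two steps. The first filters the homology for $\gamma$ by homology groups, with coefficients, of affine Springer fibers of $L_1$. It is a geometric form of the homogeneity and descent of orbital integrals due to Waldspurger, DeBacker \cite{deb} and Kim--Murnaghan \cite{km}; compare also \cite{bkv} and \cite{ts}. The second shows that certain fusion operators induce isomorphisms between the graded pieces. Its model is the proof that Coulomb branches are of finite type \cite{bfn}, and the degeneration is that of Beilinson--Drinfeld and Gaitsgory \cite{ga}. Theorem \ref{main2} is deduced by means of the toric variety that Chaudouard and Laumon \cite{cl} used for pure truncated fibers.

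The constructions of \cite{c1,c2} were made in view of the purity conjecture of Goresky, Kottwitz and MacPherson \cite{gkm1}. Calculations of Betti numbers have so far relied on purity or on pavings, as for equivalued elements \cite{gkm2} and in small rank \cite{c2,c3,tu}. The point counts of Kivinen and Tsai \cite{kt} for $\mathrm{GL}_d$ give only alternating sums. Purity cannot be taken for granted, since Su \cite{su} has found odd classes in the link homology that is expected to match these groups. The closest earlier construction is that of Gorsky, Kivinen and Oblomkov \cite{gko}. They let a Coulomb branch algebra act along the single direction $\gamma\mapsto\ep\gamma$, and conjecture that the resulting sheaf is coherent. The operators of level $i\geq2$, which reach the other directions, have no counterpart there. We also need the homology to be locally constant on the root valuation strata. This question was studied by Chen \cite{c4}, and we prove the version that we use.

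\subsection*{Notations}
Lie algebras are denoted by gothic letters, and $(\,,)$ is the Killing form of $\kg$. Levi and parabolic subgroups contain $T$, and $\Phi(H)$ is the set of roots of $T$ in $H$. For a parabolic subgroup $P=MN$, we write $f_P$ for the retraction onto the affine grassmannian of $M$ given by the Iwasawa decomposition. The standard basis of $\bz^m$ is $\be_1,\dots,\be_m$, and $a^+=\max(a,0)$. An \emph{affine fibration} is a smooth morphism whose fibers are affine spaces. All varieties are reduced. Power series serving as parameters are truncated at a large degree.

\section{Recall on affine Springer fibers}

\subsection{Affine Springer fibers via equivariant bundles}\label{bundles}

Fix $w$ and a representative $\sigma\in N_G(T)$ of finite order. Let $e$ be a multiple of this order, so divisible that all the valuations considered lie in $\frac1e\bz$. Put $u=\ep^{1/e}$, $E=\bc(\!(u)\!)$ and $\zeta=\exp(2\pi i/e)$. Let $\Gamma$ be the cyclic group of order $e$ whose generator acts on $G(E)$ by $g(u)\mapsto\sigma g(\zeta^{-1}u)\sigma^{-1}$. The group $G(E)^\Gamma$ does not depend on $e$. It is isomorphic to $G(F)$: write $\sigma=\eta(\zeta)$ for a cocharacter $\eta$ of $G$, and conjugate by $u^\eta$. An element of type $w$ can be taken in $\kt(E)^\Gamma$, and then $\Lambda=\{\ep^\mu\mid\mu\in X_*(T)^w\}$.

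For a $w$-stable Levi subgroup $L$, let $\gr_L=L(E)/L(\bc[\![u]\!])$. A point $y\in\gr_L$ is an $L$-bundle on the $u$-line, trivialized away from $0$. We write $\kl_y\subset\kl(E)$ for the lattice given by its adjoint bundle. If $y$ is fixed by $\Gamma$, its fiber $Q_y$ at $0$ is a $\Gamma$-equivariant $L$-torsor. The isomorphism class of $Q_y$ is the \emph{type} of $y$. It is locally constant and takes finitely many values.

By the dictionary between equivariant and parahoric bundles \cite{bs}, the points of $\gr_G^\Gamma$ of a given type form a partial affine flag variety of $G(F)$, with parahoric Lie algebras $\kg_y^\Gamma$. All of these varieties occur when $e$ is divisible enough. If $e$ is replaced by a multiple, the old $\gr_L^\Gamma$ is a union of types in the new one.

\begin{lem}[{\cite[\S\S2, 5]{kl}}]\label{KL}
Let $\gamma\in\kt[\![u]\!]$ be regular in $\kl$, and let $P=MN$ be a parabolic subgroup of $L$. Over each connected component of $\gr_M$, the map
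$$
f_P:\{y\in\gr_L\mid\gamma\in\kl_y\}\to\{y\in\gr_M\mid\gamma\in\mathfrak m_y\}
$$
is an iterated affine bundle, whose rank is the order of vanishing of $\prod_{\alpha\in\Phi(N)}\alpha(\gamma)$. If this order is $0$, the two sets are equal. In any case the first set lies within a distance of the apartment of $T$ that is bounded in terms of the root valuations.
\end{lem}

The first assertion is proved by filtering $N$ with vector group quotients. Each step is a torsor under the kernel of $\mathrm{ad}\,\gamma$ on the polar parts of a vector bundle. So it also holds in families of bundles modified along a moving divisor, as long as the total order of vanishing on the divisor is constant.

Let $h$ be another variable and $k\geq0$. Let $\kt(L,k)$ be the set of $\delta\in\kt[\![h]\!]$ such that $\alpha(\delta)$ has order $k$ for all $\alpha\in\Phi(L)$. Let $X^L_\delta\subset L(\!(h)\!)/L[\![h]\!]$ be the affine Springer fiber of $\delta$.

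\begin{lem}[\cite{gkm2}]\label{GKM}
The intersections of $X^L_\delta$ with the orbits of the standard Iwahori subgroup are affine spaces, and they form iterated affine bundles over $\kt(L,k)$.
\end{lem}

Hence the groups $H_*(X^L_\delta,\bz)$ form a constant local system on $\kt(L,k)$, and the same is true after intersecting with a finite union of Schubert varieties. We write $\Theta(L,k)$ for its fiber, which lives in even degrees.

\subsection{Homology and specialization}\label{homology}

The reference for sheaves is \cite{ks}. Let $R$ be $\bz$ or $\bz[\Lambda]$. Each space $Z$ below carries a free action of $\Lambda$. It is an increasing union of closed $\Lambda$-stable subspaces $Z'$, its \emph{bounded parts}, such that $\Lambda\backslash Z'$ is locally compact and semialgebraic. Let $\sL$ be the rank one local system of $R$-modules attached to $\Lambda\to R^\times$. For a complex $\sG$ of abelian sheaves, semialgebraically constructible on each $\Lambda\backslash Z'$, put
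$$
H(Z,\sG)=\varinjlim_{Z'}H^{-*}\,\mathrm{RHom}_R\big(\mathrm R\Gamma_c(\Lambda\backslash Z',\sG\otimes\sL),R\big).
$$
For $Z=\xx_\gamma$ and $\sG=\bz$, this is $H_*(\Lambda\backslash\xx_\gamma,\bz)$ or $H_*(\xx_\gamma,\bz)$, according to $R$. As in Borel--Moore homology, we have proper push-forward, smooth pull-back, and the long exact sequence of a closed subspace. Proper maps with acyclic fibers and affine fibrations induce isomorphisms.

Let $\pi:\Lambda\backslash Z'\to S$ be semialgebraic, and put $K=\mathrm R\pi_!(\sG\otimes\sL)$. We call the family \emph{locally constant} over a subset of $S$ if the cohomology sheaves of $K$ are locally constant there. Each $s\in S$ has small neighbourhoods $U$ with $\mathrm R\Gamma(U,K)=K_s$. By duality we get \emph{specialization maps}
$$
H(Z'_{s'},\sG)\to H(Z'_s,\sG),\qquad s'\in U.
$$
They are transitive, and they commute with parallel transport and with the operations above. The family is locally constant if and only if they are all isomorphisms.

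\subsection{Fibers with coefficients}\label{setting}

The induction needs a more general setting. Fix $w$-stable Levi subgroups $L=L_0\supsetneq\dots\supsetneq L_m=T$ and rational numbers $0\le r_0<r_1<\dots<r_m$. Let $\kt_i$ be the orthogonal complement of the center of $\kl_{i-1}$ in that of $\kl_i$. Let $\kt(r)$ be the set of $\Gamma$-invariant sums $\gamma=\gamma_1+\dots+\gamma_m$ with
$$
\gamma_i=\ep^{r_i}c_i+\text{higher terms}\in\kt_i[u],\qquad
\alpha(c_i)\neq0\ \text{ for }\alpha\in\Phi(L_{i-1})\setminus\Phi(L_i).
$$
It is a complement of hyperplanes in a complex vector space, hence connected.

For $s\in\frac1e\bz$, let $\cV^L_s$ be the stack of pairs formed by a $\Gamma$-equivariant $L$-torsor $Q$ and an element of $(\Ad(Q)\otimes\ep^s)^\Gamma$. It is a finite disjoint union of quotients $[V/H]$, where $V$ is an eigenspace of an automorphism of $\kl$ of finite order and $H\subset L$ is its fixed group. There are finitely many nilpotent $H$-orbits in $V$ \cite{vi}, so each is stable under scaling. An element of $(\ep^s\kl_y)^\Gamma$ has a \emph{leading term} in $\cV^L_s$, and we denote this map by $\ev$.

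Let $\sC$ be a bounded constructible complex on $\cV^L_{r_0}$, supported on the nilpotent elements. For $\gamma\in\kt(r)$ put
$$
X(\gamma)=\{y\in\gr_L^\Gamma\mid\gamma\in\ep^{r_0}\kl_y\},\qquad
H(\gamma,\sC)=H(X(\gamma),\ev^*\sC).
$$
By lemma \ref{KL}, $X(\gamma)$ stays at a bounded distance from the $\Gamma$-fixed part of the apartment of $T$. So $\Lambda\backslash X(\gamma)$ is compact, and $H(\gamma,\sC)$ is finitely generated over $R$.

The same lemma identifies the fiber $\xx_\gamma$ of the introduction with a union of types in $X(\gamma-\gamma_0)$, for $r_0=0$. Its homology is obtained by taking for $\sC$ the constant sheaf on the nilpotent cones of these types.

\section{Reduction to the Levi subgroup $L_1$}\label{reduction}

In this section $m\geq1$, and we abbreviate $r_1$ to $r$ in exponents and indices.

\subsection{The Fourier transform}\label{fourier}

The complex $\sC$ is conic. So it is the Fourier--Sato transform $\sB^\wedge$ of a constructible complex $\sB$ on the dual bundle $\cV^L_{-r_0}$ \cite[3.7.9]{ks}. Its stalk at $X$ is $\mathrm R\Gamma_c(\{Y\mid\re(X,Y)\le0\},\sB)$. Put $\langle X,Y\rangle=\mathrm{Res}\,(X,Y)\,d\ep/\ep$, and
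$$
\cT=\{(y,Y)\mid y\in\gr_L^\Gamma,\ Y\in(\ep^{-r_0}\kl_y)^\Gamma\},\qquad
\sG=\ev^*\sB\otimes\bz_{\{\re\langle\gamma,Y\rangle\le0\}}.
$$
We call $\langle\gamma,Y\rangle$ the \emph{phase}. On a bounded part, $y$ lies in a set that is compact modulo $\Lambda$, and $Y$ is taken modulo $\ep^N\kl_y$ for a large $N$. A change of $N$ only shifts the homology by an even integer. We disregard such shifts on $\cT$ and on the spaces derived from it.

If $y\notin X(\gamma)$, the phase is a non-constant affine function on each fiber of $\ev$, and a closed half-space has no compactly supported cohomology. If $y\in X(\gamma)$, the phase is the pairing of the leading terms. Pushing $\sG$ forward to $\gr_L^\Gamma$, we get
\begin{equation}\label{FT}
H(\cT,\sG)=H(\gamma,\sC).
\end{equation}

\subsection{Resolution by the building}

Let $\kB$ be the Bruhat--Tits building of $G(E)$. Convexity and distance refer to its usual metric. As a topological space, however, $\kB$ will be the quotient of the product of the affine flag variety by the closed alcove. So the facets of a given type move continuously in a partial affine flag variety.

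The extended building $\kB_L$ of $L(E)$ is the fixed locus in $\kB$ of the connected center of $L$. This center and $\Gamma$ preserve the types of the facets, so $\kB_L^\Gamma$ is a convex subcomplex. For $x\in\kB_L$, let $\kl_x$ be the parahoric Lie algebra and $\bar\kl_x$ its reductive quotient. Let $\mathrm{dp}_x$ be the Moy--Prasad depth at $x$, normalized so that multiplication by $\ep$ adds $1$. It is a concave function of $x$.

\begin{lem}\label{acyclic}
Let $C\subset\kB$ be a non-empty bounded convex subcomplex whose facets of each type form a closed subvariety. Then $C$ has the cohomology of a point.
\end{lem}

\begin{proof}
Choose a vertex $x_0\in C$, with stabilizer $\mathbf K$. For a facet $\tau$, let $\nu(\tau)$ be the dimension of its $\mathbf K$-orbit. In an apartment containing $x_0$ and $\tau$, this is the number of affine roots $a$ with $a(x_0)\ge0>a(\tau)$. The sets $\{\nu\le c\}$ are closed, and $\{\nu=0\}=\{x_0\}$. So it suffices to show that $C\cap\{\nu=c\}$ has no compactly supported cohomology for $c>0$.

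Let $\tau^+$ be the facet entered on moving slightly from $\tau$ towards $x_0$. The facets $\tau$ and $\tau^+$ have the same stabilizer in $\mathbf K$, and by convexity one lies in $C$ if and only if the other does. Comparing signs of affine roots, we see that a face $\tau'$ of $\tau$ has $\nu(\tau')=\nu(\tau)$ exactly when $\tau'^+=\tau^+$.

Hence $C\cap\{\nu=c\}$ is a disjoint union of open and closed subsets $(C\cap\mathbf K\tau)\times\tau^\flat$. Here $\tau=\tau^+$, the first factor is a variety of facets, and $\tau^\flat$ is the union of the faces $\tau'$ with $\tau'^+=\tau$. A ray from $x_0$ that meets $\tau^\flat$ meets it in a half-open segment. So $\mathrm R\Gamma_c(\tau^\flat,\bz)=0$.
\end{proof}

For $(y,Y)\in\cT$, consider the convex function on $\kB_L$
$$
\rho(x)=\max\big(0,\ r-\mathrm{dp}_x(\gamma),\ -r-\mathrm{dp}_x(Y)\big).
$$
Its value at the vertex $y$ is bounded on bounded parts of $\cT$.

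\begin{lem}\label{minimum}
There is a multiple $e'$ of $e$, depending only on $G$ and $e$, such that $\rho$ has a minimum, which lies in $\frac1{e'}\bz$. It is attained at a point of $\kB_L^\Gamma$ whose distance from $y$ is bounded in terms of $\rho(y)$.
\end{lem}

\begin{proof}
Over an apartment, the set $\{(x,a)\mid a\geq\rho(x)\}$ is a union of closed cells of the arrangement of hyperplanes $a+\alpha(x)\in\frac1e\bz$, for $\alpha\in\Phi(G)\cup\{0\}$. These cells have bounded diameter, and their vertices have $a\in\frac1{e'}\bz$ for a suitable $e'$.

Suppose that $\rho(x)\le a\in\frac1{e'}\bz$ and that $\inf\rho<a$. By convexity there is a point $x'$ near $x$ with $\rho(x')<a$. The lowest vertex of the cell of $(x',\rho(x'))$ gives a point at bounded distance from $x$ where $\rho\le a-1/e'$. Starting from $y$, we reach the minimum in at most $e'\rho(y)$ steps. The set where it is attained is closed, convex and $\Gamma$-stable, so its point nearest to $y$ is fixed by $\Gamma$.
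\end{proof}

By tame descent, the metric space $\kB_L^\Gamma$ does not depend on $e$, and so neither does the minimum. We may therefore assume that $e'=e$. Put
$$
\cY=\{(y,Y,x)\in\cT\times\kB_L^\Gamma\mid\gamma\in\ep^r\kl_x,\ Y\in\ep^{-r}\kl_x\}.
$$
The bounded parts are defined by bounding the distance from $x$ to $y$. We keep the name $\sG$ for the pull-back of $\sG$.

\begin{prop}\label{homogeneity}
The projection induces an isomorphism $H(\cY,\sG)\to H(\cT,\sG)$.
\end{prop}

\begin{proof}
For $a\in\frac1e\bn$, let $\cY^a\subset\cT\times\kB_L^\Gamma$ be defined by $\rho(x)\le a$, and let $\cT^a$ be its image in $\cT$. Thus $\cY^0=\cY$. The sets $\{x\mid\ep^N\kg_y\subset\kg_x\}$ are bounded convex subcomplexes which exhaust the building. Restrict $x$ to such a set, with $N$ large, and work over a bounded part of $\cT$. Then $\cY^a$ maps properly onto $\cT^a$ by lemma \ref{minimum}, with acyclic fibers by lemma \ref{acyclic}. So $\cT^a$ is closed, and $\cY^a\to\cT^a$ induces an isomorphism on homology, also over $\cT^a\setminus\cT^{a-1/e}$.

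Each bounded part of $\cT$ lies in some $\cT^a$. It remains to prove that, for $a>0$, the open subset $\cY^a_{\min}\subset\cY^a$ where $\min\rho=a$ has no homology.

At a point of $\cY^a$, let $A,B\in\bar\kl_x$ be the images of $\ep^{a-r}\gamma$ and $\ep^{a+r}Y$. Both elements are topologically nilpotent, so $A$ and $B$ are nilpotent. By convexity, $\min\rho<a$ if and only if $\rho<a$ somewhere arbitrarily near $x$. This happens exactly when $A$ and $B$ lie in the nilradical of a common parabolic subalgebra of $\bar\kl_x$. Hence $\cY^a_{\min}$ is defined by a condition on $(x,B)$. Since commuting nilpotent elements lie in a common nilradical, this condition implies $[A,B]\ne0$.

Fix the type of the facet of $x$, and bound the distance from $y$ to this facet. By base change, it is enough to show that $\mathrm R\Gamma_c$ of $\sG$ vanishes on the fiber over each pair $(x,B)$. The element $[\gamma,Y]$ is $\Gamma$-invariant and $[A,B]\neq0$, so there is $Z\in(\ep^{2a}\kl_x)^\Gamma$ with $\langle\gamma,[Z,Y]\rangle=1$ on the whole fiber. The group $\{\exp(sZ)\mid s\in\bc\}$ acts on the pairs $(y,Y)$ in the fiber and preserves $\ev^*\sB$. For $j\geq2$, the series $(\gamma,\mathrm{ad}(Z)^jY)$ has valuation at least $2a>0$. Therefore
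$$
\langle\gamma,\Ad(\exp sZ)Y\rangle=\langle\gamma,Y\rangle+s.
$$
So the fiber is a product with a factor $\bc$, and $\sG$ is an external product with $\bz_{\{\re\,s\le0\}}$. The vanishing follows.
\end{proof}

\subsection{The strata}\label{strata}

Filter $\cY$ by the dimension of the facet of $x$. The pieces are products of open facets with spaces $\cY_J$, in which $x$ is a facet of type $J$. After replacing $e$ by a multiple, the barycenters of these facets become points of $\gr_L^\Gamma$. For this new $e$, each $\cY_J$ is open and closed in
$$
\cY^\circ=\{(y,Y,x)\in\cT\times\gr_L^\Gamma\mid\gamma\in\ep^r\kl_x,\ Y\in\ep^{-r}\kl_x\}.
$$
Here $\sC$ and $\sB$ are extended by zero to the new types.

The group $\Gamma$ acts on the $L$-dominant coweights, through the element of $W_Lw$ that preserves the positive roots of $L$. Let $X^+$ be the monoid of fixed ones. The position of $y$ relative to $x$ is an element $v\in X^+$. We write $\cY_v\subset\cY^\circ$ for the corresponding stratum.

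Put $\gamma'=\gamma-\gamma_1$. It belongs to the setting of \S\ref{setting} for $L_1\supsetneq\dots\supsetneq L_m$ and $r_1<\dots<r_m$.

\begin{lem}\label{descent}
There is a constructible complex $\sB_v$ on $\cV^L_{-r}$, supported on the nilpotent elements and depending only on $\sC,r_0,r,v$, such that
$$
H(\cY_v,\sG)=H(\gamma',\sC_v).
$$
Here $\sC_v$ is the pull-back of $\sB_v^\wedge$ to the nilpotent cone of $\cV^{L_1}_r$ by the map $N\mapsto c_1+N$.
\end{lem}

\begin{proof}
For a fixed $x\in\gr_L^\Gamma$, consider the pairs $(y,Y)\in\cT$ with $y$ in position $v$ and $Y\in\ep^{-r}\kl_x$. They form a variety of finite type. Push $\ev^*\sB$ forward with compact supports along the map that takes the leading term of $Y$ at $x$. The result is equivariant under the stabilizer of $x$, an extension of $\mathrm{Aut}(Q_x)^\Gamma$ by a pro-unipotent group. So it defines a complex $\sB_v$ on $\cV^L_{-r}$. Its support is nilpotent, because $r>r_0$ makes $\ep^rY$ topologically nilpotent.

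On $\cY_v$ the phase is the pairing of the leading terms at $x$. So the push-forward of $\sG$ to $\{x\mid\gamma\in\ep^r\kl_x\}$ is $\ev^*\sB_v^\wedge$. By lemma \ref{KL} applied to $\ep^{-r}\gamma$, this set is $X(\gamma')\subset\gr_{L_1}^\Gamma$. On it $\ev(\gamma)=c_1+\ev(\gamma')$, and $\ev(\gamma')$ is nilpotent.
\end{proof}

\begin{prop}\label{constancy}
The families $(X(\gamma),\ev^*\sC)$ and $(\cY_v,\sG)$ are locally constant over $\kt(r)$.
\end{prop}

\begin{proof}
We use induction on $m$. For $m=0$ the base is a point. The following micro-support argument is familiar for character sheaves on Lie algebras \cite{mi}.

Let $V_1\subset V$ be the fibers of $\cV^{L_1}_r$ and $\cV^L_r$ over an equivariant $L_1$-torsor. Let $(X,Y)$ be a covector in the micro-support of $\sB_v^\wedge$ on $V$. Then $[X,Y]=0$ by equivariance, and $Y$ is nilpotent by \cite[5.5.5]{ks}. Suppose that $X\in V_1$ is close to $c_1+N$, with $N\in V_1$ nilpotent. Then $\mathrm{ad}\,X$ is invertible on $\kl/\kl_1$, so $Y\in\kl_1$. This shows that $V_1$ is non-characteristic there, and that $Y$ is orthogonal to the center of $\kl_1$. By \cite[5.4.13, 5.4.5]{ks}, the restriction of $\sB_v^\wedge$ to $V_1$ is locally constant in the directions of this center.

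Thus $\sC_v$ is locally independent of $c_1$. Lemma \ref{descent} and the induction hypothesis give the assertion for $\cY_v$. It follows for the bounded parts of $\cY$, which are finite unions of products of open facets with open and closed subsets of the $\cY_v$. The maps in proposition \ref{homogeneity} and in (\ref{FT}) are defined in families, so they commute with specialization. Passing to the limit over the bounded parts, we find that the specialization maps for $X(\gamma)$ are isomorphisms.
\end{proof}

\section{Finite generation}

\subsection{The fusion operators}\label{fusion}

Fix $\gamma\in\kt(r)$, and put $r(n)_i=r_i+n_1+\dots+n_i$. Let $\kt^+(n)\subset\kt(r(n))$ be the set of elements whose leading coefficients are positive multiples of $c_1,\dots,c_m$. It is convex and contains $\gamma(n)$. By proposition \ref{constancy}, the groups $H(\xi,\sC)$ for $\xi\in\kt^+(n)$ are canonically isomorphic. We call this group $M_n$, and put
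$$
M(\sC)=\bigoplus_{n\in\bn^m}M_n.
$$

Let $1\le i\le m$, $k\geq0$ and $\xi\in\kt^+(n)$. For small $z\ge0$ put $h=\ep+z$ and
\begin{equation}\label{family}
\xi[z]=\xi_1+\dots+\xi_{i-1}+h^k(\xi_i+\dots+\xi_m).
\end{equation}
This lies in $\kt^+(n)$ for $z>0$, and in $\kt^+(n+k\be_i)$ for $z=0$. Let $\gr_{L,z}$ be the Beilinson--Drinfeld grassmannian of $L$-bundles on the $u$-line trivialized away from $uh=0$. From now on, $\kl_y$ is the module of sections of the adjoint bundle on the formal neighbourhood of this divisor. Put
$$
X_z=\{y\in\gr_{L,z}^\Gamma\mid\xi[z]\in\ep^{r_0}\kl_y\}.
$$
The leading term at $u=0$ defines the complex $\ev^*\sC$ on the whole family.

For $z>0$, the zeros of $h$ form the free $\Gamma$-orbit of $p=z^{1/e}\exp(\pi i/e)$, and $h$ is a local coordinate at $p$. Since $z$ is small, $\alpha(\xi[z])$ vanishes at $p$ to order $k$ for $\alpha\in\Phi(L_{i-1})$, and does not vanish there for the other roots of $L$. Let $\delta\in\kt(L_{i-1},k)$ be the expansion of $\xi[z]$ at $p$. By lemma \ref{KL},
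$$
X_z=X(\xi[z])\times X^{L_{i-1}}_\delta\quad(z>0),\qquad X_0=X(\xi[0]).
$$

The lattice $\Lambda$ acts on the second factor through $T[\![h]\!]$. A branch of $\log\ep$ on the half-plane $\re\,\ep<0$ extends this action to $\Lambda\otimes\br$. Using an equivariant continuous map from the first factor to $\Lambda\otimes\br$, which is unique up to homotopy, we untwist the product so that $\Lambda$ acts on the first factor only. We do this in all such products below.

For $\theta\in\Theta(L_{i-1},k)$ and $c\in M_n$, we define $\theta c\in M_{n+k\be_i}$ to be the specialization at $z=0$ of $c\times\theta$. Here the second factor is cut down to a finite union of Schubert varieties carrying $\theta$. When $\xi$ varies too, the family is locally constant on $z>0$ and on $z=0$. So the result does not depend on $\xi$, and we may even let $\xi$ depend on $z$.

\begin{lem}\label{commute}
The fusion operators commute.
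\end{lem}

\begin{proof}
Apply (\ref{family}) twice, with parameters $z_1$ and $z_2$. Consider the small $(z_1,z_2)\in\bc^2$ with $\re\,z_1>0$, $\re\,z_2>0$ and $z_1\ne z_2$. Over this set the fibers are triple products, the family is locally constant, and $c\times\theta_1\times\theta_2$ is a flat section. Indeed, the first factor is locally constant on the whole product of half-discs, which is simply connected. Our set is connected, so this section has a well-defined specialization at $(0,0)$. By transitivity it can be computed through real parameters, letting either $z_2$ or $z_1$ tend to $0$ first. The results are $\theta_1\theta_2c$ and $\theta_2\theta_1c$.
\end{proof}

We call $M(\sC)$ \emph{finitely generated} if it is so over a polynomial ring over $R$ in finitely many fusion operators. Each $M_n$ is finitely generated over $R$, so this is equivalent to the existence of $N$ and of finitely many operators with $k\geq1$ such that
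\begin{equation}\label{criterion}
M_n=\sum_{\theta\text{ of level }i}\theta\,M_{n-k\be_i}\qquad\text{whenever }n_i\ge N.
\end{equation}
Theorem \ref{main1} is therefore a special case of the following result, whose proof occupies the rest of the section.

\begin{thm}\label{general}
In the setting of \S\ref{setting}, the module $M(\sC)$ is finitely generated.
\end{thm}

\subsection{Lifting the operators}\label{lifting}

We apply \S\ref{reduction} to $\xi\in\kt^+(n)$, so that now $r=r_1+n_1$. The choices of $e$ made there do not depend on $n$.

The spaces $\cT$, $\cY$ and $\cY^\circ$ extend to the family (\ref{family}). For $\cT_z$, take $y\in\gr_{L,z}^\Gamma$, take $Y$ modulo $(\ep h)^N\kl_y$, and let the phase be the sum of the residues of $(\xi[z],Y)\,d\ep/\ep$ along $\ep h=0$. The proof of (\ref{FT}) works in the family. For $\cY_z$, glue the family of buildings from the Beilinson--Drinfeld families of partial affine flag varieties with parahoric structure at $u=0$ \cite{ga,zhu}, and impose
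$$
\xi[z]\in\ep^rf\,\kl_x,\qquad Y\in\ep^{-r}f^{-1}\kl_x,
$$
where $f=h^k$ if $i=1$ and $f=1$ if $i\geq2$. Define $\cY_z^\circ$ by the same conditions. At $z=0$ we get the spaces attached to $\xi[0]$. For $z>0$ we get the product of the space attached to $\xi[z]$ with a factor at $p$, whose points we write $(y_p,Y_p,x_p)$. We use two kinds of cycles in this factor.

\begin{enumerate}
\item Let $i\geq2$ and $\theta\in\Theta(L_{i-1},k)$. The triples with $y_p=x_p\in X^{L_{i-1}}_\delta$ and $Y_p\in\kl_{y_p}$ form a vector bundle over $X_\delta^{L_{i-1}}$. We take the pull-back of $\theta$.

\item Let $i=1$ and $\lambda\in X^+$. Let $\cW^\circ_{k,\lambda}$ be the set of triples where $x_p$ is the base point, $y_p$ lies in the $L[\![h]\!]$-orbit of $h^\lambda$, and $Y_p\in\kl_{y_p}\cap h^{-k}\kl[\![h]\!]$. It is a vector bundle over this orbit. We take the fundamental class of its closure $\cW_{k,\lambda}$.
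\end{enumerate}

The residue $\phi_p$ at $p$ vanishes on both cycles. So we can multiply a class by either of them and specialize, using proposition \ref{constancy}. This defines operators $\theta$ and $\omega_{k,\lambda}$ on $\bigoplus_nH(\cY,\sG)$ and on $\bigoplus_nH(\cY^\circ,\sG)$. They respect the filtration by the dimension of the facet of $x$, and the decomposition by types.

Under proposition \ref{homogeneity} and (\ref{FT}), these operators become fusion operators. This is clear for the first kind. For the second, let $\cT_p^-$ be the set of pairs $(y_p,Y_p)$ with $\re\,\phi_p\le0$. As in \S\ref{fourier}, its homology is $\Theta(L,k)$. The restriction map $\sG\to\sG\boxtimes\bz_{\cT_p^-}$ on $\cT_z$ allows us to multiply by any class on $\cT_p^-$, and this agrees with the product of \S\ref{fusion}. The cycle $\cW_{k,\lambda}$ does not depend on $\delta$, so it defines an element of $\Theta(L,k)$. Then $\omega_{k,\lambda}$ is fusion with this element.

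Put $|v|=\sum_{\alpha\in\Phi(G)}|\alpha(v)|$. This is a $W_L$-invariant norm, strictly increasing for the dominance order of $L$. So the sets $\bigcup_{|v|\le c}\cY_v$ form a closed filtration of $\cY^\circ$. It gives a spectral sequence
\begin{equation}\label{ss}
E^1=\bigoplus_{n,v}H(\cY_v,\sG)\ \Longrightarrow\ \bigoplus_nH(\cY^\circ,\sG).
\end{equation}

Suppose that $y$ is in position $v$ relative to $x$ at $u=0$. For a cycle of the first kind, the limits at $z=0$ are in positions $\le v$. For $\cW_{k,\lambda}$ they are in positions $\le v+e\lambda$, and the inequality is strict for limits coming from $\cW_{k,\lambda}\setminus\cW^\circ_{k,\lambda}$. Hence $\theta$ preserves the filtration and $\omega_{k,\lambda}$ shifts it by $e|\lambda|$. Both act on the relative groups of the filtration, and so on the spectral sequence.

The proof of lemma \ref{commute} uses only the product decomposition and local constancy. It shows that the operators commute on all the groups considered here.

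\subsection{The leading terms}

Put $d=e(r-r_0)>0$. The linear forms
$$
\alpha(v)\quad(\alpha\in\Phi(G)),\qquad d+\alpha(v)\quad(\alpha\in\Phi(L)\cup\{0\})
$$
divide the real vector space of pairs $(d,v)$ into finitely many relatively open cones, according to their signs.

\begin{prop}\label{leading}
Suppose that $(k,\lambda)$ lies in the closure of the cone containing $(d,v)$. Then $\omega_{k,\lambda}$ maps the summand $(n,v)$ of $E^1$ isomorphically onto the summand $(n+k\be_1,v+e\lambda)$.
\end{prop}

\begin{proof}
Take $\xi=\gamma(n)$, so that $\xi[z]=h^k\xi$. The hypothesis gives $|v+e\lambda|=|v|+e|\lambda|$. By the description of the limits above, the image lies in the stated summand, and the map is computed by specialization in the family
$$
\cU_z=\cY_v\times\cW^\circ_{k,\lambda}\quad(z>0),\qquad \cU_0=\cY_{v+e\lambda}.
$$
In this family $x$ runs through the fixed set $\{x\in\gr_L^\Gamma\mid\xi\in\ep^r\kl_x\}$. We will map $\cU$ smoothly to a constant family.

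Forget $\Gamma$ for a moment, and trivialize $x$. Let $\widehat\co_z$ be the completion of $\bc[u]$ along $uh=0$, and put $g_z=u^vh^\lambda$. For every $z$, including $0$, the point $y$ runs through the orbit of $g_z$ under $L(\widehat\co_z)$. Let $S_z$ be the stabilizer, and let $\kw_z$ be the set of values of $\ep^rh^kY$ at $y=g_z$. By the hypothesis on signs, for every $z$ we have
\begin{align*}
\mathrm{Lie}(S_z)&=\bigoplus_\alpha u^{\alpha(v)^+}h^{\alpha(\lambda)^+}\,\kl_\alpha\otimes\widehat\co_z,\\
\kw_z&=\bigoplus_\alpha u^{(d+\alpha(v))^+}h^{(k+\alpha(\lambda))^+}\,\kl_\alpha\otimes\widehat\co_z,
\end{align*}
where $\alpha$ runs through $\Phi(L)\cup\{0\}$. So the orbits form a smooth family, the open stratum of a Beilinson--Drinfeld Schubert variety, and the $Y$ form a vector bundle over it.

Grade $\kl$ by $v$. Let $P^-$ and $P^+$ be the parabolic subgroups with Lie algebras $\kl_{\le0}$ and $\kl_{\geq0}$, and let $L_v$ be their intersection. Put
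$$
S=P^-\times_{L_v}P^+,\qquad \kw=\kl_{\le-d}\times_{\kl_{-d}}\kl_{\geq-d}.
$$
Evaluate at $u=0$ an element and its conjugate by $g_z^{-1}$; in the case of $\kw_z$, first divide the conjugate by $u^dh^k$. This gives maps $S_z\to S$ and $\kw_z\to\kw$. They are surjective for every $z$. For instance, if $d+\alpha(v)\le0$ then $k+\alpha(\lambda)\le0$, so no factor $h$ obstructs the first evaluation. If $d+\alpha(v)\geq0$ then $k+\alpha(\lambda)\geq0$, so none obstructs the second.

Let $Q$ be an $L$-torsor, and add to $(y,Y)$ an isomorphism $Q_y\cong Q$. We obtain a map
\begin{equation}\label{core}
\big(L(\widehat\co_z)\times Q\big)\times^{S_z}\kw_z\longrightarrow(Q_x\times Q)\times^S\kw .
\end{equation}
Together with the coordinate $z$, it is a smooth morphism. It does not depend on the trivialization of $x$.

Now restore $\Gamma$, and let $Q$ be equivariant. Since $v,\lambda\in X^+$, the generator of $\Gamma$ sends $g_z$ to $l\,g_z\zeta^{-v}l^{-1}$, for an element $l\in N_L(T)$ independent of $z$. So $\Gamma$ acts on the target of (\ref{core}), independently of $z$, and the map is equivariant. It remains smooth on the fixed points. Divide by $\mathrm{Aut}(Q)^\Gamma$, and let $x$ and the type of $Q$ vary. We get a stack $\cK$, and a smooth morphism from $\cU$ to the product of $\cK$ with the $z$-line.

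The second component in $\kw$ is the leading term of $Y$ at $y$. The phase is the pairing of the first component with the leading term of $\xi$ at $x$. Hence $\sG$ is pulled back from $\cK$.

The same construction with $(k,\lambda)=(0,0)$ gives a map $\cY_v\to\cK$, which is an affine fibration. Indeed, in this case a fiber of (\ref{core}) is an affine bundle over a homogeneous space of the first congruence subgroup of $L(\bc[\![u]\!])$. That subgroup is pro-unipotent, so the $\Gamma$-fixed part of the fiber is an affine space. For the same reason $\cU_0\to\cK$ is an affine fibration. For $z>0$, the map $\cU_z\to\cK$ is the projection to $\cY_v$ followed by the above fibration, up to a rescaling by powers of $z$.

We may treat $\cK$ as a space, since base change along $\cY_v\to\cK$ alters none of the homology groups. A class $c$ on $\cY_v$ is the pull-back of a unique class $b$ on $\cK$. Then $c\times[\cW^\circ_{k,\lambda}]$ is the pull-back of $b$ to $\cU_z$. Smooth pull-back commutes with specialization, so $\omega_{k,\lambda}c$ is the pull-back of $b$ to $\cU_0$. Both pull-backs are isomorphisms, which proves the proposition.
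\end{proof}

\begin{proof}[Proof of theorem \ref{general}]
We use induction on $m$, the case $m=0$ being clear. For fixed $n_1$ and $v$, let $E^1(d,v)$ be the sum over $n_2,\dots,n_m$ of the summands of (\ref{ss}). By lemma \ref{descent} it is the module $M(\sC_v)$ for the chain $L_1\supsetneq\dots\supsetneq L_m$.

This identification respects the operators of level $i\geq2$. Indeed, on $E^1(d,v)$ they are computed in the subfamily where $y$ and $x$ agree away from $u=0$ and have relative position $v$ there. The proof of lemma \ref{descent} applies to this subfamily, and pushes it forward to the fusion family for $L_1$ and $\sC_v$. By induction, each $E^1(d,v)$ is finitely generated.

The pair $(d,v)$ runs through $\big(e(r_1-r_0)+e\bn\big)\times X^+$. By Gordan's lemma, those pairs lying in a given cone $C$ form finitely many translates of the finitely generated monoid
$$
\{(ek,e\lambda)\in\overline C\mid k\in\bn,\ \lambda\in X^+\}.
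$$
By proposition \ref{leading}, $E^1$ is generated by finitely many $E^1(d,v)$ under finitely many $\omega_{k,\lambda}$. So it is a finitely generated module over a noetherian polynomial ring. Its subquotient $E^\infty$ is then finitely generated. The filtration is exhaustive and bounded below, so the same holds for $\bigoplus_nH(\cY^\circ,\sG)$, and for its direct summands $\bigoplus_nH(\cY_J,\sG)$.

The long exact sequences of the finite filtration by the dimension of the facet now show that $\bigoplus_nH(\cY,\sG)$ is finitely generated. By proposition \ref{homogeneity} and \S\ref{lifting}, this module is $M(\sC)$.
\end{proof}

\section{The fundamental domain}

In this section $\xx$ is the affine grassmannian, $\gamma\in\kt(\co)$, $e=1$ and $\Lambda=X_*(T)$. By lemma \ref{KL} we may replace $G$ by the derived group of $L_0$, so we assume that $L_0=G$. Homology means integral singular homology. Our families are proper modulo $\Lambda$, so they can be triangulated equivariantly and compatibly with the subsets below. Retracting a neighbourhood of a fiber onto it, we obtain specialization maps on chains. For $\xx_\gamma$ they induce the maps of \S\ref{homology} with $R=\bz[\Lambda]$.

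\subsection{Truncation and the toric variety}

Each maximal parabolic subgroup $Q$ has a fundamental weight $\varpi_Q$. For a parabolic subgroup $P$, let $\Omega_P=\{\varpi_Q\mid Q\supset P\}$. For $x\in\xx_\gamma$ and $\varpi=\varpi_Q$ put
$$
\varphi_x(\varpi)=\max_{\Pi_\gamma}\varpi-\max_{\ec(x)}\varpi .
$$
If $x$ is represented by $g$, the last term is the order of the pole of $g^{-1}v_\varpi$, where $v_\varpi$ is an extremal vector of weight $\varpi$. So $\varphi_x(\varpi)$ is upper semicontinuous. This remains true in a fusion family if we add the contributions of $0$ and $p$.

For Borel subgroups $B,B'$ that are adjacent along $\alpha\in\Phi(B)$, we have $f_B(x)-f_{B'}(x)=a\alpha^\vee$ with $0\le a\le\val\,\alpha(\gamma)$ \cite{gkm3}. Hence the differences between the vertices of $\Pi_\gamma$ and the $f_B(x)$ form a positive orthogonal family in the sense of Arthur. Their convex hull $\Delta(x)$ is a lattice polytope with support function $\varphi_x$. We have $\ep^\mu x\in F_\gamma$ if and only if $\mu\in\Delta(x)$. Put
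$$
Z_P=\{x\in\xx_\gamma\mid\varphi_x\geq0\text{ on }\Omega_P\},\qquad
\Lambda_P=\{\mu\in\Lambda\mid\varpi(\mu)\le0\text{ for }\varpi\in\Omega_P\}.
$$
Then $Z_P$ is closed and $\Lambda_P$-stable, $Z_G=\xx_\gamma$, and $\bigcap_BZ_B=F_\gamma$. The schemes $U_P=\mathrm{Spec}\,\bz[\Lambda_P]$ are the charts of the projective toric scheme $\Sigma$ defined by the Weyl fan.

\begin{lem}\label{toric}
The groups $H_q(Z_P)$ are the sections over $U_P$ of a coherent sheaf $\mathscr H_q$ on $\Sigma$. There is a spectral sequence
$$
H^j(\Sigma,\mathscr H_q)\Longrightarrow H_{q-j}(F_\gamma),
$$
which is functorial in the diagram of spaces $(Z_P)$.
\end{lem}

\begin{proof}
Triangulate $\xx_\gamma$ equivariantly, with $\varphi_x$ constant on each open simplex. The translates of the simplex through $x$ that lie in $Z_P$ are indexed by the $\mu$ with $\varpi(\mu)\le\varphi_x(\varpi)$ for $\varpi\in\Omega_P$. They form a basis of the sections over $U_P$ of the line bundle with polytope $\Delta(x)$. This bundle is generated by its global sections. So it has no higher cohomology, and its $H^0$ has the basis $\Delta(x)\cap\Lambda$; the proof in \cite[\S3.5]{ful} works over $\bz$.

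Thus the chains of the $Z_P$ form a bounded complex of acyclic coherent sheaves, whose global sections are the chains of $F_\gamma$. The \v Cech complex for the covering $(U_B)$ gives the spectral sequence.
\end{proof}

We also need one step of the Arthur--Kottwitz reduction of \cite{c1}. Let $P\neq G$. Choose a maximal parabolic subgroup $Q\supset P$, put $\varpi=\varpi_Q$, and let $G'$ be the derived group of the Levi factor of $Q$. Choose a Borel subgroup in $P$, let $\alpha^\vee$ be its simple coroot with $\varpi(\alpha^\vee)=1$, and put $s=\ep^{-\alpha^\vee}$. Define $P'$ by $\Omega_{P'}=\Omega_P\setminus\{\varpi\}$. Then $Z_{P'}=\bigcup_js^{-j}Z_P$, so
\begin{equation}\label{localize}
H_*(Z_P)[s^{-1}]=H_*(Z_{P'}).
\end{equation}

The set $Z_P\setminus sZ_P$ is the part of $Z_P$ where $\varphi_x(\varpi)=0$. The face of $\Pi_\gamma$ on which $\varpi$ is maximal is a translate of the corresponding polytope for $G'$. After this translation, $f_Q$ maps $\{\varphi_x(\varpi)=0\}$ onto the affine Springer fiber of $G'$, and the polytope $\Delta$ of the image of $x$ is the $\varpi$-face of $\Delta(x)$. So $Z_P\setminus sZ_P$ is the inverse image of $Z^{G'}_{P\cap G'}$. Likewise, $F_\gamma\cap\{\varphi_x(\varpi)=0\}$ is the inverse image of the fundamental domain of $G'$. Lemma \ref{KL} gives, up to an even shift,
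\begin{equation}\label{boundary}
H_*(Z_P,sZ_P)=H_*(Z^{G'}_{P\cap G'}).
\end{equation}

\begin{lem}\label{constancyF}
The groups $H_*(Z_P)$ and $H_*(F_\gamma)$ are locally constant over $\kt(r)$.
\end{lem}

\begin{proof}
We use induction on the rank of $G$, and then on the size of $\Omega_P$. The case $P=G$ is proposition \ref{constancy}. Otherwise, consider the homology of the cone of a specialization map for $Z_P$. By (\ref{boundary}), $s$ acts on it bijectively. By (\ref{localize}), it vanishes when $s$ is inverted. So it is zero. The assertion for $F_\gamma$ follows from lemma \ref{toric}.
\end{proof}

\subsection{Fusion of fundamental domains}

For $\delta\in\kt(L,k)$, let $F^L_\delta\subset X^L_\delta$ be the fundamental domain, defined by the polytope $k\sum[0,\alpha^\vee]$, the sum being over the positive roots of $L$. Take an algebraic cycle on the total space of the family $(F^L_\delta)$, and restrict it to the fibers by the Gysin maps. By lemma \ref{constancyF}, this gives a flat section of $\delta\mapsto H_*(F^L_\delta)$. Let $\Theta^F(L,k)$ be the group of these sections.

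By semicontinuity, in the family (\ref{family}) the limits of points of $Z_P\times F^{L_{i-1}}_\delta$ lie in $Z_P$. So $\Theta^F(L_{i-1},k)$ acts by fusion on
$$
M^P=\bigoplus_nH_*\big(Z_P(\gamma(n))\big),\qquad M^F=\bigoplus_nH_*(F_{\gamma(n)}),
$$
on the relative groups (\ref{boundary}), and on the spectral sequences of lemma \ref{toric}. The operators commute, by the proof of lemma \ref{commute}. On $M^P$ they are $\Lambda_P$-linear, because $\Lambda$ acts on $F^{L_{i-1}}_\delta$ through the connected group $T[\![h]\!]$.

\begin{prop}\label{charts}
Each $M^P$ is finitely generated over a polynomial ring over $\bz[\Lambda_P]$ in finitely many of these operators.
\end{prop}

\begin{proof}
We use the same induction as in lemma \ref{constancyF}.

Let $P=G$. Each family of cells in lemma \ref{GKM} is irreducible, so its closure lies in a single translate of the family of fundamental domains. Hence $\Theta(L,k)$ is spanned by the classes $h^\mu\theta$, with $\mu\in\Lambda$ and $\theta$ in the image of $\Theta^F(L,k)$. The loop $h^\mu$ acts on the fusion family. At $z=0$ it acts as $\ep^\mu$, and for $z>0$ it acts on the first factor through the connected group $T(\co)$. So fusion with $h^\mu\theta$ is $\ep^\mu$ times fusion with $\theta$. The assertion now follows from theorem \ref{main1}.

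Let $P\neq G$. We first show that $M'=\bigoplus_nH_*(Z_P,sZ_P)$ is finitely generated. The chain of Levi subgroups for $G'$ is $(L_j\cap G')$ with the repetitions removed, and its parameters are sums of consecutive $n_j$. The family (\ref{family}) projects to a fusion family for $G'$, with Levi subgroup $L_{i-1}\cap G'$ and with $\xi$ depending on $z$. By lemma \ref{KL} in families, the open part of our family where $\varphi(\varpi)=0$ is an iterated affine bundle over that fusion family.

Any $\theta'\in\Theta^F(L_{i-1}\cap G',k)$ lifts to an element $\theta\in\Theta^F(L_{i-1},k)$. To construct it, pull the cycle back to the smooth parameter space $\kt(L_{i-1},k)$, then pull it back by $f_Q$ to the open set $\varphi(\varpi)=0$, and take the closure. Since specialization commutes with smooth pull-back, $\theta$ acts on (\ref{boundary}) as $\theta'$.

If $L_{i-1}\cap G'$ is not a torus, a large $n_i$ makes the corresponding parameter for $G'$ large. The induction hypothesis then gives (\ref{criterion}) for $M'$ at level $i$. If it is a torus, $M'_n$ does not depend on $n_i$, and the lift of the class of a point gives (\ref{criterion}). So $M'$ is finitely generated, and hence so is its submodule $M^P/sM^P$.

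By (\ref{localize}) and induction, $M^P[s^{-1}]$ is finitely generated too. So $M^P$ has a finitely generated graded submodule whose quotient $D$ satisfies $D=sD$ and $D[s^{-1}]=0$. Each $D_n$ is finitely generated over $\bz[\Lambda_P]$ by lemma \ref{toric}, so it is killed by a power of $s$. Thus $D=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main2}]
The first assertion is lemma \ref{constancyF}, since $\kt(r)$ is connected. Let $A$ be the polynomial ring over $\bz$ in finitely many operators that suffice for all $P$ in proposition \ref{charts}. The $M^P$ glue to a coherent sheaf on $\Sigma\times\mathrm{Spec}\,A$. As $\Sigma$ is projective, its cohomology is finitely generated over $A$. The spectral sequence of lemma \ref{toric} is $A$-linear, so $M^F$ is finitely generated. By (\ref{criterion}), the operators with $k=0$ can be omitted.
\end{proof}

\section{Poincar\'e series, torsion and purity}

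By proposition \ref{constancy} and lemma \ref{constancyF}, all the homology groups considered depend only on the root valuation datum. So they all occur in finitely many of the modules of theorems \ref{main1} and \ref{main2}.

\begin{proof}[Proof of corollary \ref{rational}]
Let $M$ be the integral module and $K$ a field. Both $M\otimes K$ and $\mathrm{Tor}_1^{\bz}(M,K)$ are finitely generated graded modules over $K[\theta_1,\dots,\theta_s]$. The first assertion follows from the universal coefficient theorem and the Hilbert--Serre theorem.

For the second, note that $F_\gamma$ is the fundamental domain of the traceless part of $\gamma$ for $\mathrm{SL}_{d+1}$. Split the sum according to the equalities and inequalities among $a_1,\dots,a_d$. In each part the chain $L_\bullet$ is fixed, and the distinct values of the $a_l$ are $r_i=i+n_1+\dots+n_i$, with $n\in\bn^m$ arbitrary. So each part is a monomial times a series of the first kind, in which the $i$-th variable is replaced by $\prod_{a_l\geq r_i}t_l$.
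\end{proof}

\begin{proof}[Proof of corollary \ref{uniform}]
The $\bz$-torsion of a noetherian module is a finitely generated submodule, so a single integer kills it. This proves (1).

For (2), we first show that the impure members of a family are indexed by $\{n\mid D_n\neq0\}$, for a finitely generated graded $\bq[\theta_1,\dots,\theta_s]$-module $D$.

In the split case, $T$ acts on $F_\gamma$ with finitely many fixed points. If the rational cohomology is either pure or even, the equivariant cohomology is free over that of a point. It then embeds in the equivariant cohomology of the fixed points and surjects onto $H^*(F_\gamma,\bq)$, which is therefore both pure and even. So we take for $D$ the odd part of $M^F\otimes\bq$.

In the elliptic case, $\Lambda=0$ and $\xx_\gamma$ is projective. By proposition \ref{constancy} and \cite[Theorem 3.27]{sa}, its cohomology is an admissible variation of mixed Hodge structure over $\kt(r(n))$. In particular, purity depends only on the datum. When $z$ turns around $0$, the element $\xi[z]$ describes a loop homotopic to one in the orbit of $\bc^\times$ that scales $\xi_i,\dots,\xi_m$. A polarizable integral variation of pure Hodge structure on $\bc^\times$ has semisimple and quasi-unipotent monodromy. So the monodromy is finite on the graded pieces of the weight filtration $W$, and the limit mixed Hodge structure has $W$ as its weight filtration.

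Specialization is a morphism of mixed Hodge structures, and a class $\theta$ of degree $2j$ has weight $-2j$ by lemma \ref{GKM}. Hence the pure parts $W_{-q}H_q(\xx_{\gamma(n)},\bq)$ form a submodule. We take for $D$ the quotient by it.

Finally, $D$ has a finite filtration whose quotients are shifts of quotients of the polynomial ring by homogeneous prime ideals. The degrees occurring in such a domain form the monoid generated by the degrees $k\be_i$ of its non-zero variables. This is a product of submonoids of $\bn$. So $\{n\mid D_n\neq0\}$ is eventually periodic in each coordinate, uniformly in the others, which is the assertion.
\end{proof}

\begin{rem}
The integer $N$ comes from noetherianity, and we have no explicit bound for it. The proofs use the classical topology, so they do not cover ground fields of positive characteristic. The conjecture in \cite{c2} also predicts that the topology of $F_\gamma$ depends only on the root valuations. Of this we have proved the homological form, which is what the definition of the generating series requires.
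\end{rem}

\begin{rem}
The quotient $\xx_\gamma^\xi/T$ proposed in \cite{c1} is defined by the open condition $\xi\in\ec(x)$, which is not preserved by specialization. We do not know whether its Poincar\'e polynomials have a rational generating series.
\end{rem}

\end{document}
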